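\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\title{On linear orders in dp-minimal and NIP theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ques}[thm]{Open Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Mon}{\mathcal{U}}
\newcommand{\Eq}{\mathcal{E}}
\newcommand{\Reg}{\mathcal{Z}}
\newcommand{\Lim}{\mathrm{Lim}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\dn}{{\downarrow}}

\begin{document}

\begin{abstract}
We show that a theory with an unstable formula of VC-codensity less than two interprets an infinite linear order, as does every unstable dp-minimal theory. Applying the argument to a set defined with external parameters, we also show that every unstable NIP theory has a model whose Shelah expansion interprets an infinite linear order.
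\end{abstract}

\maketitle

\section{Introduction}\label{Sec_Intro}

NIP theories are commonly pictured as being built from stable structures and linear orders. Counting types supports this picture. In a weakly o-minimal or VC-minimal theory, a formula in one variable has linearly many types over finite sets, just as in a pure set or a pure order \cite{adhms, gl}. Guingona \cite{g} extends the count to two variables in VC-minimal theories by listing a finite type space in a linear order whose neighboring entries are close on average. That order is chosen by hand, and it is much less clear when a \emph{definable} order is present. Shelah proved that an unstable NIP theory defines a partial order with infinite chains \cite[Theorem II.4.7]{sh}. The following is a long-standing problem (see \cite{sim}).

\begin{ques}\label{Ques_NIP}
Does every unstable NIP theory interpret an infinite linear order?
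\end{ques}

We know of three earlier partial answers. Hasson and Onshuus \cite{ho} answer the question positively for structures interpretable in a dense o-minimal structure. Guingona and Laskowski \cite{gl} do so for weakly VC-minimal theories, which include the VC-minimal ones. Simon \cite{sim} finds, in every unstable NIP theory, a $\bigvee$-definable linear quasi-order with an infinite chain. This settles the $\omega$-categorical case, but in general the classes of his quasi-order need not be definable.

The questions about VC-density in \cite{g} are posed at three levels: arbitrary theories, dp-minimal theories, and VC-minimal theories. For Open Question \ref{Ques_NIP}, the last level is handled by \cite{gl}, using directed families of definable sets. A dp-minimal theory comes with no such family, and to our knowledge the middle level has remained open. Our first theorem settles it, and shows that a bound on the VC-codensity of a single formula is already enough.

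\begin{thm}\label{Thm_Main}
A complete theory $T$ interprets an infinite linear order in each of the following cases.
\begin{enumerate}
\item Some formula has the order property and VC-codensity less than $2$.
\item $T$ is unstable and dp-minimal.
\end{enumerate}
\end{thm}

In (1) nothing is assumed about the other formulas of $T$. The converse of (1) is immediate, so Open Question \ref{Ques_NIP} is equivalent to a question about VC-density: does every unstable NIP theory have an unstable formula of VC-codensity less than $2$? Case (2) covers all unstable reducts of VC-minimal theories, and all unstable theories that are convexly orderable \cite{gl} or monadically NIP \cite{bl}.

Our second theorem concerns all NIP theories. The \emph{Shelah expansion} $M^\Sh$ of a structure $M$ has a predicate for the trace on $M$ of each set definable in an elementary extension. It preserves NIP \cite{sh2}.

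\begin{thm}\label{Thm_Shelah}
If some formula of $T$ has the order property and is NIP, then $T$ has a model $M$ such that $M^\Sh$ interprets an infinite linear order. In particular, this holds for every unstable NIP theory.
\end{thm}

We do not know how to remove the external parameters from Theorem \ref{Thm_Shelah}, so Open Question \ref{Ques_NIP} itself is not settled here.

The proof has two halves. In Section \ref{Sec_Nested} we obtain a linear order from a family of sets in which any two distant members are nested. Distance is measured by the length of a separating sequence, an idea close to the one behind Simon's quasi-order, and we use types of maximal rank as in local stability theory. In Section \ref{Sec_General} we produce such a family. The main new point is to count only those sequences whose members have distinct traces on finitely many auxiliary sets. Persistent failure of nestedness supplies one more auxiliary set, and infinitely many auxiliary sets force VC-codensity at least two.

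\section{VC-Codensity and Ladders}\label{Sec_Prelim}

\subsection{VC-codensity}

Let $T$ be a complete one-sorted theory with monster model $\Mon$. Formulas may have parameters. We say that $T$ \emph{interprets an infinite linear order} if some definable set of tuples carries a definable total preorder with infinitely many classes. By compactness, the parameters can then be found in any $\aleph_1$-saturated model.

For a formula $\varphi(x;y)$ and $b \in \Mon_y$, write $D_b = \varphi(\Mon;b)$. We put $\varphi^1 = \varphi$ and $\varphi^0 = \neg\varphi$. For finite $B \subseteq \Mon_y$, let $S_\varphi(B)$ be the set of complete $\varphi$-types over $B$.

\begin{defn}[VC-codensity]
The \emph{VC-codensity} of $\varphi$ is the infimum of the reals $\ell$ for which $|S_\varphi(B)| = O(|B|^\ell)$.
\end{defn}

By the Sauer--Shelah Lemma, the VC-codensity is finite exactly when $\varphi$ is NIP. The theory $T$ is \emph{dp-minimal} if, for every element $a$ and any two mutually indiscernible sequences, one of the sequences is indiscernible over $a$ (see \cite{kou}).

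\subsection{Ladders}

\begin{defn}[Ladder]
A sequence of sets $(H_i)_{i \in I}$, indexed by a linear order, is a \emph{ladder on $Z$} if there are $a_i \in Z$ such that
\[
a_i \in H_j \iff i \le j.
\]
The $a_i$ are the \emph{points} of the ladder. We call $(b_i)$ a ladder if $(D_{b_i})$ is one.
\end{defn}

A subsequence of a ladder is a ladder, with the corresponding points. The formula $\varphi$ has the order property if and only if it has ladders of every finite length.

\begin{rem}\label{Rem_Ladder}
Suppose that $(a_i, H_i)_{i<\omega}$ is such that the statement $a_i \in H_j$ has one truth value for all $i<j$ and the opposite value for all $i>j$. Then there are ladders of every finite length with points among the $a_i$ and sets among the $H_j$. To see this, use points of even index and sets of odd index, reversing the order if necessary.
\end{rem}

\begin{defn}[Split ladder]
A \emph{$k$-split ladder} for $\varphi$ consists of sequences $(b_i)_{i<\omega}$ and $(c^t_j)_{j<\omega}$, for $t<k$, such that $(b_i)$ is a ladder on
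\[
\bigcap_{t<k} \bigl( D_{c^t_{j_t}} \sd D_{c^t_{j'_t}} \bigr)
\]
for every choice of indices $j_t < j'_t$. A \emph{split ladder} is a $1$-split ladder.
\end{defn}

By compactness, a $k$-split ladder exists as soon as there are such sequences of every finite length. A $0$-split ladder is just an infinite ladder. The next lemma is a form of the standard comparison between dp-rank and VC-density (compare \cite[Proposition 3.2]{dgl}).

\begin{lem}\label{Lem_Count}
If $\varphi$ has a $k$-split ladder, then for every $n$ there is a set $B$ with $|B| \le (k+1)n$ and $|S_\varphi(B)| \ge n^{k+1}$. If moreover $k \ge 1$ and $|x|=1$, then $T$ is not dp-minimal.
\end{lem}

\begin{proof}
Choose an increasing pair of terms from each of the $k+1$ sequences. The corresponding $k+1$ symmetric differences have a common point. By Ramsey's theorem and compactness, there are $k+1$ sequences with this property that are indexed by $\mathbb{Q}$ and mutually indiscernible over the parameters of $\varphi$. So there is $a$ such that $\varphi(a;y)$ is nonconstant on each of them. This gives the second assertion.

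If $f : \mathbb{Q} \to 2$ is nonconstant, then there are $q \in \mathbb{Q}$ and $u,v<2$ such that $f$ takes the value $u$ infinitely often below $q$, it takes the value $v$ infinitely often above $q$, and $u, f(q), v$ are not all equal. Otherwise, for each $q$ the value $1-f(q)$ would occur only finitely often, and so both values would. The $n$ words $u^{l-1} f(q) v^{n-l}$, for $1 \le l \le n$, are distinct, and each is the pattern of $f$ on some increasing $n$-tuple. Apply this to $\varphi(a;y)$ on each sequence, and let $B$ consist of $n$ terms from each. By mutual indiscernibility, all $n^{k+1}$ combinations of words are realized over $B$.
\end{proof}

A family $\mathcal{F}$ of subsets of a set $X$ has \emph{$2$-rank $\ge 0$} if it is nonempty. It has \emph{$2$-rank $\ge n+1$} if, for some $a \in X$, both $\{H \in \mathcal{F} : a \in H\}$ and $\{H \in \mathcal{F} : a \notin H\}$ have $2$-rank $\ge n$.

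\begin{fact}[{\cite[Lemma 6.7.9]{hod}}]\label{Fact_Tree}
For every $L<\omega$ there is $R<\omega$ such that every family of $2$-rank $\ge R$ contains a ladder of length $L$.
\end{fact}

\subsection{Partial orders of finite width}

A partial order has \emph{finite width} if the sizes of its antichains are bounded. The following is folklore.

\begin{lem}\label{Lem_Width}
If $\Mon$ interprets an infinite partial order of finite width, then $T$ interprets an infinite linear order.
\end{lem}

\begin{proof}
We use induction on the width. The elements incomparable with a given element form a definable suborder of smaller width, so we may assume that all these sets are finite. By saturation, their sizes are bounded by some $n$.

Write $\dn a = \{c : c \le a\}$. Declare $a \preceq b$ if $\dn a \setminus \dn b$ is finite and
\[
|\dn a \setminus \dn b| \le |\dn b \setminus \dn a|.
\]
If $a$ and $b$ are comparable, then $a \preceq b$ is equivalent to $a \le b$. If not, every element of $\dn a \setminus \dn b$ is incomparable with $b$, and symmetrically, so both differences have size at most $n$. Hence $\preceq$ is definable and total.

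Suppose $a \preceq b \preceq c$. Then $\dn a \setminus \dn c$ is finite. If $\dn b \setminus \dn a$ or $\dn c \setminus \dn b$ is infinite, then so is $\dn c \setminus \dn a$. Otherwise all the differences are finite, and the signed count $|\dn b \setminus \dn a| - |\dn a \setminus \dn b|$ is additive. In both cases $a \preceq c$. Finally, the classes of $\preceq$ are antichains, so there are infinitely many of them.
\end{proof}

\section{Test Case: Nested Families}\label{Sec_Nested}

We first treat families in which distant sets are nested. For Theorem \ref{Thm_Shelah} we must allow the points of these sets to lie outside the structure.

\begin{defn}[Definable set system]
A \emph{definable set system} is a family $(D_b)_{b \in Y}$ of subsets of some set $X$, where $Y$ is definable and, for each $n$ and $s \in 2^n$, the relation
\begin{equation}\label{Eq_Pattern}
\text{``some $a \in X$ satisfies $a \in D_{b_i} \Leftrightarrow s(i)=1$ for all $i<n$''}
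\end{equation}
is a definable relation of $b_0, \dots, b_{n-1}$.
\end{defn}

Inclusions between finite Boolean combinations of the $D_b$ are then definable, and so is the property of being a ladder of a given finite length on such a combination. These notions depend only on the relations \eqref{Eq_Pattern}. We may therefore take $X$ to be the set of all functions $Y \to 2$ whose finite restrictions satisfy \eqref{Eq_Pattern}, with $D_b = \{a : a(b)=1\}$. With this convention the system makes sense in every elementary extension, and automorphisms preserving $Y$ and \eqref{Eq_Pattern} act on $X$.

\begin{defn}[Spread]
Let $\Eq$ be a finite set of equivalence relations on $Y$. A sequence in $Y$ is \emph{$\Eq$-spread}, or just \emph{spread}, if its terms are pairwise inequivalent under every member of $\Eq$.
\end{defn}

\begin{thm}\label{Thm_Nested}
Let $(D_b)_{b \in Y}$ be a definable set system in $\Mon$, and let $\Eq$ be a finite set of definable equivalence relations on $Y$. Suppose that $Y$ contains spread ladders of every finite length. Suppose also that there is $k \ge 1$ such that, for all $b,b' \in Y$,
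\begin{equation}\label{Eq_Nested}
\text{if $Y$ contains a spread ladder of length $k$ on $D_{b'} \setminus D_b$, then $D_b \subseteq D_{b'}$.}
\end{equation}
Then $T$ interprets an infinite linear order.
\end{thm}

The proof occupies the rest of this section. By Lemma \ref{Lem_Width}, it suffices to interpret an infinite partial order of finite width. Fix a countable set $A$ over which $Y$, the members of $\Eq$, and the relations \eqref{Eq_Pattern} are defined.

For $b,b' \in Y$, let $d(b,b') \in \omega \cup \{\infty\}$ be the supremum of the lengths of finite spread ladders in $Y$ on $D_b \sd D_{b'}$. For $r<\omega$ the relation $d(b,b') \le r$ is $A$-definable. Put
\[
B(b,r) = \{b' \in Y : d(b,b') \le r\} \quad\text{and}\quad K = 2k.
\]

\begin{lem}\label{Lem_Metric}
\leavevmode
\begin{enumerate}
\item $d$ satisfies the triangle inequality.
\item If $d(b,b') \ge K$, then $D_b$ and $D_{b'}$ are comparable under inclusion.
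\item A spread ladder contained in $B(b,r)$ has length at most $2r+1$.
\end{enumerate}
\end{lem}

\begin{proof}
A ladder on $Z \cup Z'$ can be divided, according to the location of its points, into a ladder on $Z$ and a ladder on $Z'$. This gives (1) and, together with \eqref{Eq_Nested}, also (2). If $c_0, \dots, c_n$ is a spread ladder in $B(b,r)$, then $c_1, \dots, c_n$ is a ladder on $D_{c_n} \setminus D_{c_0}$. Hence $n \le d(c_0,c_n) \le 2r$.
\end{proof}

By compactness, choose an $A$-indiscernible spread ladder $(b_j)_{j \in \mathbb{Q}}$ in $Y$. For $j<j'$ we have $d(b_j,b_{j'}) = \infty$ and, by \eqref{Eq_Nested}, $D_{b_j} \subsetneq D_{b_{j'}}$. Let $P \subseteq Y$ be the set of realizations of $\tp(b_0/A)$.

\begin{lem}\label{Lem_Dichotomy}
At least one of the following holds.
\begin{itemize}
\item[(a)] For some $r$, the ball $B(b_0,r)$ contains an infinite spread sequence.
\item[(b)] There is ${\sim} \in \Eq$ such that, for every $s$, the set $P \cap B(b_0,s)$ meets only finitely many $\sim$-classes.
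\end{itemize}
\end{lem}

\begin{proof}
Call $\mathcal{I} \subseteq \Eq$ \emph{good} if, for some $r$, the set $P \cap B(b_0,r)$ contains an infinite $\mathcal{I}$-spread sequence. A constant sequence shows that $\emptyset$ is good. Let $\mathcal{I}$ be maximal among good sets, with witness $r$. If $\mathcal{I} = \Eq$, then (a) holds.

Otherwise, fix ${\sim} \in \Eq \setminus \mathcal{I}$. By Ramsey's theorem and maximality, we may take the $\mathcal{I}$-spread sequence inside one $\sim$-class. An automorphism over $A$ moves its first term to any given $b \in P$. So the $\sim$-class of every $b \in P$ contains an infinite $\mathcal{I}$-spread sequence in $P \cap B(b,2r)$.

Suppose that $e_0, e_1, \dots \in P \cap B(b_0,s)$ are pairwise $\sim$-inequivalent. Recursively choose a term $e'_n$ of the sequence attached to $e_n$ so that $e'_0, \dots, e'_n$ is $\mathcal{I}$-spread. This is possible because the earlier choices exclude only finitely many terms. Then $(e'_n)$ lies in $P \cap B(b_0,s+2r)$ and shows that $\mathcal{I} \cup \{\sim\}$ is good, a contradiction. Hence (b) holds.
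\end{proof}

In each case we will attach to the members of $P$ certain objects of which only finitely many occur in any one ball. We begin with (b), where the objects are equivalence classes.

\begin{lem}\label{Lem_CaseB}
If \textup{(b)} holds, then $\Mon$ interprets an infinite partial order of finite width.
\end{lem}

\begin{proof}
Let $N$ be the number of $\sim$-classes that meet $P \cap B(b_0,3K)$. The same number works for every center in $P$. By compactness there is a definable $Y_1$, with $P \subseteq Y_1 \subseteq Y$, such that $Y_1 \cap B(b,3K)$ meets at most $N$ classes for every $b \in Y_1$.

Consider the pairs $(C,e)$ where $C$ is a class of $\sim$ restricted to $Y_1$, $e \in Y_1$, and $C \cap B(e,2K) = \emptyset$. For such a pair, put
\begin{align*}
Q(C,e) &= \{c \in C : D_c \supseteq D_e\}, \\
G(C,e) &= \{b \in Y : D_b \supseteq D_c \text{ for some } c \in Q(C,e)\}.
\end{align*}
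The sets $G(C,e)$ form a uniformly definable family, which we order by inclusion.

\emph{The family is infinite.} For each integer $j$, the elements $b_{j+1}, \dots, b_{j+N+1}$ lie in distinct classes, so one of these classes $C$ misses $B(b_j,2K)$. Then $G(C,b_j)$ contains $b_l$ for all $l \ge j+N+1$ and for no $l<j$. Letting $j$ vary gives infinitely many distinct sets.

\emph{For fixed $C$, the sets $G(C,e)$ form a chain.} If $D_e$ and $D_{e'}$ are comparable, then so are $Q(C,e)$ and $Q(C,e')$. Suppose they are not, so that $d(e,e')<K$. If $c \in Q(C,e)$, then $d(c,e')>K$, so $D_c$ is comparable with $D_{e'}$. The inclusion $D_c \subseteq D_{e'}$ would give $D_e \subseteq D_{e'}$. Hence $c \in Q(C,e')$, and by symmetry $Q(C,e) = Q(C,e')$.

\emph{The width is at most $N+1$.} Let $G(C_l,e_l)$, for $0 \le l \le n$, be pairwise incomparable. The classes $C_l$ are then distinct. Write $Q_l = Q(C_l,e_l)$. For each $l \ge 1$, incomparability gives $u_l \in Q_0$ such that $D_{u_l}$ includes no $D_c$ with $c \in Q_l$, and $v_l \in Q_l$ such that $D_{v_l}$ includes no $D_c$ with $c \in Q_0$. In particular,
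\[
D_{v_l} \not\subseteq D_{u_l} \quad\text{and}\quad D_{u_{l'}} \not\subseteq D_{v_l} \quad\text{for all } l,l' \ge 1.
\]
It follows that $d(u_l,v_l)<K$.

Suppose that $d(u_l,u_{l'}) \ge 2K$. Exchanging $l$ and $l'$ if necessary, we have $D_{u_{l'}} \subseteq D_{u_l}$. Since $d(u_{l'},v_l)>K$, the sets $D_{u_{l'}}$ and $D_{v_l}$ are comparable. This forces $D_{v_l} \subseteq D_{u_{l'}} \subseteq D_{u_l}$, a contradiction. Therefore $v_1, \dots, v_n$ all lie in $B(u_1,3K)$. They lie in distinct classes, so $n \le N$.
\end{proof}

In case (a), the objects will be limits of spread sequences. For a ball $B = B(b,r)$, let $\Lim(B)$ be the set of all $H \subseteq X$ with the following property: for every finite $F \subseteq X$ and all $c_1, \dots, c_n \in Y$, there is $c \in B$ such that $D_c \cap F = H \cap F$ and $c$ is inequivalent to each $c_i$ under each member of $\Eq$.

This is a closed subset of the compact space $2^X$, and it increases with $B$. If $B$ contains an infinite spread sequence, then any ultralimit of the corresponding sets belongs to $\Lim(B)$.

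\begin{lem}\label{Lem_Limits}
Let $B = B(b,r)$.
\begin{enumerate}
\item The points of a finite ladder in $\Lim(B)$ are also the points of a spread ladder in $B$. In particular, the length of such a ladder is at most $2r+1$.
\item Every $H \in \Lim(B)$ is a Boolean combination of finitely many sets $D_c$.
\item The Cantor--Bendixson rank of $\Lim(B)$ is bounded by a finite number depending only on $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Replace the sets of the ladder, one at a time, by sets $D_c$ that agree with them on the points, keeping the parameters spread. Then apply Lemma \ref{Lem_Metric}(3).

(2) Suppose not. We can then recursively choose $c_n \in B$, $a_n \in H$ and $a'_n \in X \setminus H$ so that
\begin{itemize}
\item $c_0, \dots, c_n$ is spread,
\item $D_{c_n}$ agrees with $H$ at $a_j$ and $a'_j$ for all $j<n$, and
\item $a_n$ and $a'_n$ belong to the same sets among $D_{c_0}, \dots, D_{c_n}$.
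\end{itemize}
By Ramsey's theorem, we may assume that the truth value of $a_j \in D_{c_l}$ is the same for all $j>l$. If it is false, apply Remark \ref{Rem_Ladder} to the points $a_j$. If it is true, apply it to the points $a'_j$. In either case $B$ contains arbitrarily long spread ladders, contrary to Lemma \ref{Lem_Metric}(3).

(3) We claim that every $H \in \Lim(B)$ has a neighborhood in $\Lim(B)$ containing no ladder of length $2k+1$. Suppose that $H$ is a counterexample, and let $V$ be any neighborhood of $H$. Take a ladder $G_0, \dots, G_{2k}$ in $V$, with points $a_0, \dots, a_{2k}$. Let $V'$ consist of the members of $V$ that agree with $H$ at these points.

Suppose first that $H$ contains $k$ of the points $a_1, \dots, a_{2k}$. For each $G \in V'$, these $k$ points lie in $G \setminus G_0$, and by (1) they are the points of a spread ladder in $Y$. If there were $z \in G_0 \setminus G$, then parameters in $B$ approximating $G_0$ and $G$ at $z$ and at the $k$ points would contradict \eqref{Eq_Nested}. Hence $G_0 \subsetneq G$ for all $G \in V'$. Otherwise $H$ omits $k$ of the points, and the same argument gives $G \subsetneq G_{2k}$ for all $G \in V'$.

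Thus every neighborhood of $H$ has a member that is strictly comparable with all members of a smaller neighborhood. Iterating, we obtain an infinite chain in $\Lim(B)$. A chain of $n+1$ sets contains a ladder of length $n$, so this contradicts (1) and proves the claim.

By induction on $n$, every neighborhood of a point of Cantor--Bendixson rank $\ge n$ has $2$-rank $\ge n$. Indeed, an open neighborhood of a point of rank $\ge n+1$ contains two distinct points of rank $\ge n$, and these differ at some $a \in X$. Now (3) follows from the claim and Fact \ref{Fact_Tree}.
\end{proof}

\begin{lem}\label{Lem_CaseA}
If \textup{(a)} holds, then $\Mon$ interprets an infinite partial order of finite width.
\end{lem}

\begin{proof}
The spaces $\Lim(B(b_0,s))$ increase with $s$, are eventually nonempty, and have bounded rank. Choose $r$ such that they have the same rank $\rho \ge 0$ for all $s \ge r$. For $b \in P$ and $s \ge r$, let $F(b,s)$ be the set of points of rank $\rho$ in $\Lim(B(b,s))$. By compactness of this space, $F(b,s)$ is finite and nonempty, and its size does not depend on $b \in P$. Since Cantor--Bendixson derivatives are monotone,
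\begin{equation}\label{Eq_TopRank}
F(b',r) \subseteq F(b,s) \quad\text{whenever } b,b' \in P \text{ and } B(b',r) \subseteq B(b,s).
\end{equation}

By Lemma \ref{Lem_Limits}(2), there is a Boolean term $\tau$ such that some member of $F(b_0,r)$ has the form $\tau(w) := \tau(D_{w_1}, \dots, D_{w_l})$. The set of $w \in Y^l$ with $\tau(w) \in F(b_0,r)$ is definable, because $F(b_0,r)$ is finite. It is invariant under automorphisms fixing $Ab_0$. Hence it is defined by $\theta(w;b_0)$ for some formula $\theta(w;y)$ over $A$. For $b \in Y$, put
\[
F'(b) = \{\tau(w) : w \in Y^l \text{ and } \models \theta(w;b)\}.
\]
If $b \in P$, then $F'(b)$ is a nonempty subset of $F(b,r)$.

Suppose that $e,e' \in P$ and that $H \in F'(e)$ and $H' \in F'(e')$ are incomparable. Approximating them at two points gives $c \in B(e,r)$ and $c' \in B(e',r)$ with $D_c$ and $D_{c'}$ incomparable. Thus $d(e,e')<2r+K$, and \eqref{Eq_TopRank} gives $H' \in F(e,3r+K)$. Consequently every antichain in $\bigcup_{b \in P} F'(b)$ has size at most $|F(b_0,3r+K)|$. By compactness, the same bound holds for
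\[
\mathcal{H} = \bigcup_{b \in Y_1} F'(b)
\]
for some definable $Y_1$ with $P \subseteq Y_1 \subseteq Y$. The partial order $(\mathcal{H},\subseteq)$ is interpretable.

To see that $\mathcal{H}$ is infinite, we check that the sets $F'(b_j)$ are pairwise disjoint. Suppose that $H \in F'(b_j) \cap F'(b_{j'})$ with $j \ne j'$. Take a spread ladder of length $2r+1$ on $D_{b_j} \sd D_{b_{j'}}$. Choose $c \in B(b_j,r)$ and $c' \in B(b_{j'},r)$ such that $D_c$ and $D_{c'}$ agree with $H$ at its points. Each of these points then lies in $D_{b_j} \sd D_c$ or in $D_{b_{j'}} \sd D_{c'}$. Hence $2r+1 \le 2r$, a contradiction.
\end{proof}

Lemmas \ref{Lem_Dichotomy}, \ref{Lem_CaseB}, \ref{Lem_CaseA} and \ref{Lem_Width} together prove Theorem \ref{Thm_Nested}.

\section{General NIP Theories}\label{Sec_General}

We now show that a formula with the order property and no split ladder gives rise to a system as in Theorem \ref{Thm_Nested}. Both main theorems will follow from this.

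\subsection{Setting up}

Fix $\varphi(x;y)$, and again write $D_b = \varphi(\Mon;b)$. A \emph{region} is a Boolean combination of finitely many sets $D_b$. For a region $Z$, write $b \sim_Z b'$ if $D_b \cap Z = D_{b'} \cap Z$. A subset of $\Mon_y$ is \emph{basic} if it is a Boolean combination of finitely many sets, each of which has the form $\varphi(a;\Mon)$ or is a class of some $\sim_Z$. A \emph{rectangle} is a product $X \times Y$ of a region and a basic set.

Let $\Reg$ be a finite set of regions. A sequence is \emph{$\Reg$-spread} if it is spread with respect to $\{\sim_Z : Z \in \Reg\}$. A rectangle $X \times Y$ is \emph{$\Reg$-large} if $Y$ contains $\Reg$-spread ladders on $X$ of every finite length. By compactness, it then contains such a ladder indexed by $\mathbb{Q}$. A region $X$ is \emph{$\Reg$-large} if $X \times \Mon_y$ is.

\begin{defn}[Defect]
Let $(z,c) \in X \times Y$, and let $t<2$ be such that $\varphi^t(z;c)$ holds. We call $(z,c)$ a \emph{$\Reg$-defect} of $X \times Y$, of \emph{sign} $t$, if the rectangle
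\begin{equation}\label{Eq_Defect}
\{a \in X : \neg\varphi^t(a;c)\} \times \{b \in Y : \neg\varphi^t(z;b)\}
\end{equation}
is $\Reg$-large.
\end{defn}

For example, a defect of sign $1$ is a point $z \in D_c$ such that there are long spread ladders whose points lie outside $D_c$ and whose sets omit $z$.

\subsection{The construction}

We first show that ubiquitous defects allow us to add a region to $\Reg$.

\begin{lem}\label{Lem_Descent}
Suppose that every $\Reg$-large rectangle has a $\Reg$-defect, and let $X$ be a $\Reg$-large region. Then there is a set $E$, of the form $D_e$ or $\Mon_x \setminus D_e$, such that $X \cap E$ is $(\Reg \cup \{X \setminus E\})$-large.
\end{lem}

\begin{proof}
We construct decreasing $\Reg$-large rectangles $X_j \times Y_j$, starting from $X \times \Mon_y$. Given $X_j \times Y_j$, choose a defect $(z_j,c_j)$, of sign $t_j$. The corresponding rectangle \eqref{Eq_Defect} contains a $\Reg$-spread ladder indexed by $\mathbb{Q}$. Let $p_j$ be its point of index $0$. The sets of positive index contain $p_j$ and those of negative index omit it. So \eqref{Eq_Defect} stays large when we impose $\varphi^{t_j}(p_j;y)$. It also stays large when we discard the $\sim_Z$-classes of $c_j$ for $Z \in \Reg$, since each class contains at most one term of a spread ladder. Let $X_{j+1} \times Y_{j+1}$ be the resulting rectangle. For all $a \in X_{j+1}$ and $b \in Y_{j+1}$ we have
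\begin{equation}\label{Eq_Descent}
\neg\varphi^{t_j}(a;c_j), \qquad \neg\varphi^{t_j}(z_j;b), \qquad \varphi^{t_j}(p_j;b),
\end{equation}
and $b \not\sim_Z c_j$ for all $Z \in \Reg$.

Passing to a subsequence, assume that $t_j = t$ for all $j$. By saturation, choose $e \in \bigcap_j Y_j$, and put $E = \varphi^t(\Mon;e)$. By \eqref{Eq_Descent}, we have $p_j \in X \cap E$ and $z_j \in X \setminus E$ for all $j$.

Let $j<l$. Then $\varphi^t(z_j;c_j)$ holds and $\varphi^t(z_j;c_l)$ fails, so $c_j \not\sim_{X \setminus E} c_l$. Thus $(c_j)$ is $(\Reg \cup \{X \setminus E\})$-spread. Moreover, $\varphi^t(p_j;c_l)$ holds and $\varphi^t(p_l;c_j)$ fails. By Remark \ref{Rem_Ladder}, the $c_j$ form arbitrarily long ladders on $X \cap E$.
\end{proof}

Next we show that this cannot go on forever.

\begin{prop}\label{Prop_NoDefect}
Suppose that $\varphi$ has the order property and no split ladder. Then, for some finite set $\Reg$ of regions, some $\Reg$-large rectangle has no $\Reg$-defect.
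\end{prop}

\begin{proof}
Suppose not. We construct regions $X_0 \supseteq X_1 \supseteq \cdots$ and $Z_0, Z_1, \dots$ such that $X_m$ is $\Reg_m$-large, where $\Reg_m = \{Z_i : i<m\}$. The order property lets us start with $X_0 = \Mon_x$.

Given $X_m$, take $E_m$ from Lemma \ref{Lem_Descent} and put $Z_m = X_m \setminus E_m$. Choose a $\Reg_{m+1}$-spread ladder $(b^m_q)_{q \in \mathbb{Q}}$ on $X_m \cap E_m$ that is indiscernible over all parameters used so far. For each integer $s \ge 1$, put
\[
W^m_s = D_{b^m_s} \setminus D_{b^m_{-s}}.
\]
For $i<m$, call the pair $(i,m)$ \emph{tied} if $Z_i \cap W^m_1 \cap \dots \cap W^m_n \ne \emptyset$ for every $n$. Indiscernibility has two consequences.
\begin{itemize}
\item If $(i,m)$ is tied, then $(b^m_q)$ is a ladder on $Z_i$.
\item If $(i,m)$ is not tied, then there is $n$ such that each point of $Z_i$ lies in fewer than $n$ of the sets $W^m_s$.
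\end{itemize}
Choose $n_m \ge 1$ that works for all untied pairs $(i,m)$, let $r_m = m n_m + 1$, and put
\[
X_{m+1} = X_m \cap E_m \cap W^m_1 \cap \dots \cap W^m_{r_m}.
\]
This region contains the points of our ladder with index in $(-1,1)$, so it is $\Reg_{m+1}$-large. This completes the construction.

By Ramsey's theorem and compactness, there is a sequence $(c_j)_{j<\omega}$ that is $\Reg_m$-spread for every $m$ and indiscernible over all the parameters above. For each $i$, choose
\[
z_i \in Z_i \cap (D_{c_0} \sd D_{c_1}).
\]
By the choice of $r_m$, there is $1 \le s \le r_m$ such that $z_i \notin W^m_s$ for every $i<m$ with $(i,m)$ untied. Write $L_m = D_{b^m_{-s}}$ and $U_m = D_{b^m_s}$. Since $Z_i \subseteq X_{m+1}$ for $i>m$, we have
\begin{equation}\label{Eq_Later}
z_i \in U_m \setminus L_m \quad\text{for all } i>m.
\end{equation}
For $i<m$, either $(i,m)$ is tied, or $z_i \in L_m$, or $z_i \notin U_m$. By Ramsey's theorem, there is an infinite $I \subseteq \omega$ such that one of these alternatives holds for all $i<m$ in $I$.

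Suppose it is the second or the third. By \eqref{Eq_Later} and Remark \ref{Rem_Ladder}, the sets $L_m$ (in the second case) or $U_m$ (in the third) form arbitrarily long ladders on $D_{c_0} \sd D_{c_1}$. As $(c_j)$ is indiscernible over their parameters, the same sets form ladders on $D_{c_j} \sd D_{c_{j'}}$ for all $j<j'$. So $\varphi$ has a split ladder.

Suppose instead that all pairs from $I$ are tied. Shrinking $I$, we may assume that there is a single $t$ with $E_i = \varphi^t(\Mon;e_i)$ for all $i \in I$. For $i<i'$ in $I$ we then have
\[
Z_{i'} \subseteq E_i \setminus E_{i'} \subseteq D_{e_i} \sd D_{e_{i'}}.
\]
So, for $m \in I$, the sequence $(b^m_q)$ is a ladder on $D_{e_i} \sd D_{e_{i'}}$ whenever $i<i'<m$ are in $I$. Again $\varphi$ has a split ladder, by compactness. Both cases contradict the hypothesis.
\end{proof}

\begin{cor}\label{Cor_Nested}
Suppose that $\varphi$ has the order property and no split ladder. Then there are a finite set $\Reg$ of regions and a rectangle $X \times Y$ such that the system $(D_b \cap X)_{b \in Y}$, with $\Eq = \{\sim_Z : Z \in \Reg\}$, satisfies the hypotheses of Theorem \ref{Thm_Nested}. In particular, $T$ interprets an infinite linear order.
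\end{cor}

\begin{proof}
Take $\Reg$ and $X \times Y$ from Proposition \ref{Prop_NoDefect}. By saturation there is $n \ge 1$ such that, for all $(z,c) \in X \times Y$, the rectangle \eqref{Eq_Defect} contains no $\Reg$-spread ladder of length $n$. We verify \eqref{Eq_Nested} with $k = 2n$.

Let $b,b' \in Y$, and suppose that $Y$ contains a spread ladder of length $2n$ on $X \cap (D_{b'} \setminus D_b)$. Suppose also that $z \in X \cap (D_b \setminus D_{b'})$. Either $n$ sets of the ladder omit $z$, or $n$ of them contain $z$. In the first case we get a spread ladder of length $n$ in the rectangle \eqref{Eq_Defect} associated with $(z,b)$. In the second we get one in the rectangle associated with $(z,b')$. Both are impossible, so $D_b \cap X \subseteq D_{b'} \cap X$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{Thm_Main}]
In case (1), the given formula has no split ladder, by Lemma \ref{Lem_Count}. In case (2), some parameter-free formula $\varphi(x;y)$ with $|x|=1$ has the order property \cite[Theorem II.2.13]{sh}, and it has no split ladder by the same lemma. Now apply Corollary \ref{Cor_Nested}.
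\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Shelah}]
Let $\varphi(x;y)$ be NIP with the order property. By Lemma \ref{Lem_Count} and the Sauer--Shelah Lemma, there is a largest $k$ for which $\varphi$ has a $k$-split ladder. Fix one, say $(b_i)$ and $(c^t_j)$ for $t<k$. Let $M_0$ be a model containing it and the parameters of $\varphi$.

\emph{An external region.} Fix a nonprincipal ultrafilter on $\omega$, and write $\forall^* j$ for ``for almost all $j$.'' Take $N_0 \succeq M_0$ containing a tuple $\bar c = (c_t,c'_t)_{t<k}$ such that, for every formula $\theta$ over $M_0$,
\[
\models \theta(\bar c) \iff \forall^* j_0\, \forall^* j'_0 \cdots \forall^* j_{k-1}\, \forall^* j'_{k-1} \quad \models \theta\bigl( (c^t_{j_t},c^t_{j'_t})_{t<k} \bigr).
\]
If $\theta(\bar c)$ holds and $n<\omega$, then there are $n$-element sets $I_t \subseteq \omega$, for $t<k$, such that $\theta$ holds for all choices of $j_t<j'_t$ in $I_t$. Indeed, whenever $\forall^* j\, \forall^* j'\, \chi(j,j')$, we can choose $n$ indices one at a time so that every increasing pair satisfies $\chi$. Choose $I_0$ in this way, with $\chi$ the remainder of the statement. Then choose $I_1$ using the conjunction over all increasing pairs from $I_0$, and so on.

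Put
\[
R = \bigcap_{t<k} (D_{c_t} \sd D_{c'_t}).
\]
Every finite initial segment of $(b_i)$ is a ladder on $R$.

Suppose that, for every $n$, there are $b'_0, \dots, b'_{n-1}$ and $e_0, \dots, e_{n-1}$ in $M_0$ such that $(b'_i)$ is a ladder on $R \cap (D_{e_j} \sd D_{e_{j'}})$ for all $j<j'<n$. For each $n$, this property of the chosen parameters is a formula $\theta(\bar c)$ over $M_0$. The sets $I_t$ found above, together with compactness, then give a $(k+1)$-split ladder. This contradicts the choice of $k$, so such parameters fail to exist for some $n$.

\emph{Passing to the pair.} Let $(N,M)$ be a monster model of the theory of the pair $(N_0,M_0)$, with $\bar c$ and the parameters of $\varphi$ named. Then $M \preceq N$ are models of $T$. By the preceding paragraphs, the formula of the pair
\[
\varphi^*(x;y) := \varphi(x;y) \wedge x \in R \wedge y \in M
\]
has the order property and no split ladder. Apply Corollary \ref{Cor_Nested} to $\varphi^*$, obtaining $\Reg$ and $X \times Y$. Every term of a ladder for $\varphi^*$ lies in $M$, so the hypotheses of Theorem \ref{Thm_Nested} remain true when $Y$ is replaced by $Y' = Y \cap M_y$.

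Each instance $\varphi^*(N;b)$ is either empty or equal to $R \cap \varphi(N;b)$. Hence $X$, and every other region for $\varphi^*$, is definable in $N$ in the language of $T$. Consequently, on parameters from $M$, each of the following is the trace of a formula in the language of $T$ with parameters in $N$:
\begin{itemize}
\item the relations $\sim_Z$, for regions $Z$;
\item the basic set $Y'$;
\item the relations \eqref{Eq_Pattern} for the system $(\varphi^*(N;b) \cap X)_{b \in Y'}$.
\end{itemize}
Let $M^+$ be the expansion of $M$ by $Y'$, the relations \eqref{Eq_Pattern}, and the $\sim_Z$ for $Z \in \Reg$. This is a reduct of $M^\Sh$. It is $\aleph_1$-saturated, being definable in $(N,M)$ over finitely many parameters.

In $M^+$ we have a definable set system satisfying the hypotheses of Theorem \ref{Thm_Nested}. These hypotheses are expressed by first-order sentences, so the theorem applies to $\mathrm{Th}(M^+)$. By saturation, $M^+$ itself interprets an infinite linear order, and therefore so does $M^\Sh$.
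\end{proof}

The local form of the argument also gives a statement about finite graphs. Note that no coloring of the vertices is allowed.

\begin{cor}\label{Cor_Graphs}
Let $\mathcal{C}$ be a class of finite graphs in which vertex neighborhoods form ladders of unbounded length. Suppose that the neighborhoods have $o(n^2)$ distinct traces on any set of $n$ vertices, uniformly over $\mathcal{C}$. Then a single first-order interpretation, with parameters, defines linear orders of unbounded length in members of $\mathcal{C}$.
\end{cor}

\begin{proof}
Take a nonprincipal ultraproduct of a sequence of members of $\mathcal{C}$ with longer and longer ladders. It is $\aleph_1$-saturated, and its adjacency relation has the order property. By Lemma \ref{Lem_Count}, that relation has no split ladder. Now apply Corollary \ref{Cor_Nested} and {\L}o\'s's theorem.
\end{proof}

\subsection{Concluding remarks}

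External parameters enter the proof of Theorem \ref{Thm_Shelah} through the region $R$. Passing to $R$ removes all split ladders at once, but $R$ is a limit of definable regions and we have no definable substitute for it. When $k=0$ no limit is needed, and the order is interpretable in $T$. By Theorem \ref{Thm_Main}, in a counterexample to Open Question \ref{Ques_NIP} every unstable formula would have VC-codensity at least two. The first case we leave open is therefore that of an NIP theory with an unstable formula of VC-codensity exactly two.

\end{document}
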